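\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Exact mobility edges at every frequency and every phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized Aubry--Andr\'e model and the quasi-periodic mosaic model are known to have exact mobility edges for Diophantine frequencies and typical phases. We locate the edge of the localized spectrum of both models for every irrational frequency and every phase. It is determined by an explicit exponent which measures frequency and phase resonances jointly. Between this edge and the classical one the spectrum is singular continuous. The threshold holds for all even analytic potentials at energies of acceleration one, and it is new already for the almost Mathieu operator.
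\end{abstract}
\maketitle

\section{Introduction}

Since Anderson's work \cite{And}, one expects the localized and the extended states of a disordered medium to be separated by critical energies, called \textit{mobility edges} (ME). In one dimension ME can be produced by quasi-periodic potentials, and two models with closed formulas for them were proposed in \cite{GPD,WXZ}. Wang, Xia, You, Zheng and Zhou \cite{WXYZZ} proved these formulas. For Diophantine frequencies, they obtained absolutely continuous spectrum on one side of the ME for every phase, and Anderson localization on the other side for almost every phase. In this paper we find the edge of localization with no condition on the frequency or the phase.

We first recall what is known for the almost Mathieu operator (AMO). It is the case $v(x)=2\lambda\cos2\pi x$ of
\begin{equation}\label{H}
(H_{v,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n ,\qquad \alpha\notin\mathbb Q .
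\end{equation}
Put $\br x=|2\sin\pi x|$ for $x\notin\Z$ and $\br x=1$ for $x\in\Z$. Frequency resonances and phase resonances are measured by
$$\beta(\alpha)=\limsup_{|m|\to\infty}\frac{-\ln\br{m\alpha}}{|m|},\qquad
\delta(\alpha,\theta)=\limsup_{|m|\to\infty}\frac{-\ln\br{2\theta+m\alpha}}{|m|}.$$
The phase is \textit{completely resonant} if $2\theta+k_0\alpha\in\Z$ for some $k_0\in\Z$; in that case $\delta=\beta$. For $|\lambda|>1$, the AMO passes from singular continuous spectrum to localization at
\begin{itemize}
\item $\ln|\lambda|=\beta$ if $\delta=0$ (see \cite{JL18}, and \cite{AYZ} for almost every phase);
\item $\ln|\lambda|=\delta$ if $\beta=0$ \cite{JL24};
\item $\ln|\lambda|=2\beta$ if $\theta$ is completely resonant \cite{Liu25,Liu26}.
\end{itemize}
These cases suggest the threshold $\beta+\delta$. However, Liu \cite{Liu24} and He--Wang \cite{HW} constructed pairs $(\alpha,\theta)$ with $\beta,\delta>0$ for which it is $\max\{\beta,\delta\}$. To our knowledge, no formula has been available for a general pair.

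We show that the threshold is always
\begin{equation}\label{defB}
\B(\alpha,\theta)=\limsup_{|m|\to\infty}\ -\frac1{|m|}\sum_{j\in(0,m]}\ln\big(\br{j\alpha}\br{2\theta+j\alpha}\big)\in[0,\infty].
\end{equation}
Here and below $(0,m]$ means $[m,0)$ if $m<0$. When neither argument is an integer, $\br{j\alpha}\br{2\theta+j\alpha}=|2\cos2\pi\theta-2\cos2\pi(\theta+j\alpha)|$. So $\B$ is the exponential rate of the denominators in the leading term of the large coupling expansion of an AMO eigenfunction.

\subsection{ME for the generalized Aubry--Andr\'e model}
The generalized Aubry--Andr\'e (GAA) model is \eqref{H} with
$$v_1(x)=\frac{2\lambda\cos2\pi x}{1-\tau\cos2\pi x},\qquad \lambda\ne0,\quad|\tau|<1 .$$
On the spectrum, the ME of \cite{GPD,WXYZZ} can be written as $|\tau E+2\lambda|=2$.

\begin{theorem}\label{thm-gaa}
Let $\alpha$ be irrational and $\theta\in\R$. Put $\B=\B(\alpha,\theta)$ and
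$$\Xi=2\cosh\B+2\sqrt{1-\tau^2}\,\sinh\B .$$
\begin{enumerate}
\item $H_{v_1,\alpha,\theta}$ has Anderson localization in $\{E:|\tau E+2\lambda|>\Xi\}$.
\item Its spectrum in $\{E:2<|\tau E+2\lambda|<\Xi\}$ is purely singular continuous.
\end{enumerate}
\end{theorem}

\subsection{ME for the quasi-periodic mosaic model}
Let $\kappa\ge1$ and $\lambda\neq0$. The mosaic model is $(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n$, where $V_n=2\lambda\cos2\pi(\theta+n\alpha)$ for $n\in\kappa\Z$ and $V_n=0$ otherwise. Define polynomials in $E$ by $a_0=0$, $a_1=1$ and $a_{j+1}=Ea_j-a_{j-1}$. The ME of \cite{WXZ,WXYZZ} are the solutions of $|\lambda a_\kappa(E)|=1$.

\begin{theorem}\label{thm-mosaic}
Let $\alpha$ be irrational and $\theta\in\R$. Put $\B=\B(\kappa\alpha,\theta)$.
\begin{enumerate}
\item The mosaic model has Anderson localization in $\{E:|\lambda a_\kappa(E)|>e^{\B}\}$.
\item Its spectrum in $\{E:1<|\lambda a_\kappa(E)|<e^{\B}\}$ is purely singular continuous.
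\end{enumerate}
\end{theorem}

For example, if $\kappa=2$, localization begins at $E=\pm e^{\B(2\alpha,\theta)}/|\lambda|$.

\begin{remark}\rm
The localization results of \cite{WXYZZ} belong to the case $\B=0$. For Diophantine $\alpha$, the spectrum is purely absolutely continuous in $\{|\tau E+2\lambda|<2\}$, respectively $\{|\lambda a_\kappa(E)|<1\}$, for every $\theta$ \cite{WXYZZ}. For such $\alpha$ the spectral type is therefore now known at every phase, apart from the edges themselves.

Two matters are not treated here. We prove nothing new about absolute continuity on the subcritical side; see \cite{A01,A23} for non-Diophantine frequencies. We also do not decide whether the edge of localization is itself an eigenvalue. This concerns finitely many energies when $\tau\ne0$, respectively $\kappa\ge2$. For the AMO both behaviors occur on the transition line \cite{AJZ}.
\end{remark}

\subsection{Other models}
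Both theorems follow from a statement at fixed energy. Let $L(E)$ be the Lyapunov exponent and $\omega(E)$ Avila's acceleration (see Section \ref{pre}). Call $u$ \textit{subexponential} if $\limsup_{|n|\to\infty}|n|^{-1}\ln|u_n|\le0$.

\begin{theorem}\label{main}
Let $v\in C^\omega(\T,\R)$ be even, $\alpha$ irrational, and $\theta,E\in\R$.
\begin{enumerate}
\item If $L(E)<\B(\alpha,\theta)$, then $E$ is not an eigenvalue of $H_{v,\alpha,\theta}$.
\item If $L(E)>\B(\alpha,\theta)$ and $\omega(E)=1$, then every nonzero subexponential solution of $H_{v,\alpha,\theta}u=Eu$ satisfies
$$\limsup_{|n|\to\infty}\frac{\ln(|u_n|^2+|u_{n-1}|^2)}{2|n|}=-\big(L(E)-\B(\alpha,\theta)\big).$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{amo}
For every irrational $\alpha$ and every $\theta$, the AMO has Anderson localization if $\ln|\lambda|>\B(\alpha,\theta)$, and purely singular continuous spectrum if $0<\ln|\lambda|<\B(\alpha,\theta)$.
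\end{corollary}

For even potentials of acceleration one, localization was proved by Han--Schlag \cite{HS} for Diophantine $\alpha$, and by Han \cite{Han} for $L>\beta$, in both cases at non-resonant phases. Ge--Jitomirskaya \cite{GJ} obtained the transition at $L=\beta$ for almost every phase without assuming evenness. For completely resonant phases, part (1) of Theorem \ref{main} is Liu's theorem \cite{Liu26}.

\subsection{Coexistence of resonances}
The new exponent compares with the old ones as follows.

\begin{proposition}\label{arith}
\begin{enumerate}
\item $\max\{\beta,\delta\}\le\B\le2\beta+\delta$.
\item $\B=\delta$ if $\beta=0$; $\B=\beta$ if $\delta=0$; and $\B=2\beta$ if $\theta$ is completely resonant.
\item If $0<\beta(\alpha)<\infty$ and $2\beta(\alpha)<\delta_0<\infty$, there is $\theta$ with $\delta(\alpha,\theta)=\delta_0$ and $\B(\alpha,\theta)=2\beta(\alpha)+\delta_0$.
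\end{enumerate}
\end{proposition}

By (2), Corollary \ref{amo} contains the three transitions listed above. By (3), the AMO can fail to have any eigenvalue although $\ln|\lambda|>\beta+\delta$. So $\beta+\delta$ is not an upper bound for the threshold either.

\subsection{Main ingredients of the proof}
We argue along an arbitrary sequence of lengths $N\to\infty$, and discard all factors $e^{o(N)}$.

\smallskip\noindent\textbf{Resonances at a given scale.}
In this limit the sum in \eqref{defB} has a constant density $\chi$ and a discrete set of atoms. Only a few patterns of atoms can occur.

\smallskip\noindent\textbf{Absence of eigenvalues.}
Each resonance gives a translated or reflected copy of the solution which almost solves the equation. Used as test functions, these copies improve the upper bound on transfer matrices by one small factor per resonance. In particular $L$ is replaced by $L-\chi$. The need for improved numerator bounds was recognized by Liu \cite{Liu25}. We combine our bound with a Wronskian comparison, an idea of Jitomirskaya--Simon \cite{JS} that was made sharp in \cite{JL24}.

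\smallskip\noindent\textbf{Anderson localization.}
We count zeros of determinants through the acceleration, following Han--Schlag \cite{HS}. This allows us to use Jitomirskaya's interpolation argument \cite{J99} away from the resonances. Interpolation with double nodes then shows that a Feynman--Hellmann sum is not exponentially small. This turns the Wronskian comparison into a sharp inequality at each resonance. What remains is an elementary problem about piecewise linear functions.

\section{Preliminaries}\label{pre}
We write $\|x\|$ for the distance from $x\in\R$ to $\Z$, and $C,c$ for positive constants.

\subsection{Continued fraction expansion}
The denominators $q_n$ of the convergents of $\alpha$ satisfy
\begin{equation}\label{cf}
\frac1{2q_{n+1}}\le\|q_n\alpha\|\le\frac1{q_{n+1}},\qquad \|j\alpha\|\ge\|q_{n-1}\alpha\|\quad(0<|j|<q_n).
\end{equation}
The next lemma is a weak form of an estimate in \cite{AJ}.

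\begin{lemma}\label{period}
Let $q=q_n$, $x\in\R$, and let $I\subset\Z$ be an interval with $|I|\le q$. If $j_0$ minimizes $\|x+j\alpha\|$ on $I$, then $\sum_{j\in I\setminus\{j_0\}}\ln\br{x+j\alpha}=o(q)$, uniformly in $x$ and $I$.
\end{lemma}
\begin{proof}
The continuous function $\phi_\varepsilon(x)=\ln\max\{\varepsilon,|2\sin\pi x|\}$ has mean $O(\varepsilon)$. By unique ergodicity its sum over $I$ is $O(\varepsilon q)+o(q)$. The points $x+j\alpha$ are $1/(2q)$-separated. Hence, for $j\neq j_0$, replacing $\phi_\varepsilon$ by $\ln\br\cdot$ changes the sum by at most $\sum_{1\le i\le C\varepsilon q}\ln(C\varepsilon q/i)=O(\varepsilon q)$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Cocycle, Lyapunov exponent}
Fix an even analytic $v$ and a real energy $E$. For $I=[n_1,n_2]\subset\Z$ let
$$S(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad M_I(x)=S(x+n_2\alpha)\cdots S(x+n_1\alpha),$$
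and let $P_I(x)=\det(E-H_{v,\alpha,x}|_I)$. We omit the argument when $x=\theta$. Then
\begin{equation}\label{MP}
M_I=\begin{pmatrix}P_{[n_1,n_2]}&-P_{[n_1+1,n_2]}\\P_{[n_1,n_2-1]}&-P_{[n_1+1,n_2-1]}\end{pmatrix}.
\end{equation}
A \textit{solution} means a real solution of $H_{v,\alpha,\theta}u=Eu$. We put $U(n)=(u_n,u_{n-1})^T$ and normalize $\|U(0)\|=1$. Then $U(n_2+1)=M_IU(n_1)$, and Cramer's rule gives
\begin{equation}\label{green}
P_Iu_n=P_{[n+1,n_2]}u_{n_1-1}+P_{[n_1,n-1]}u_{n_2+1},\qquad n\in I .
\end{equation}
The Lyapunov exponent is $L=L(E)=\lim_{n\to\infty}\frac1n\int_\T\ln\|M_{[1,n]}(x)\|dx$. By Furman's theorem \cite{F} and the product rule,
\begin{equation}\label{furman}
\sup_{x\in\T}\|\partial_x^iM_I(x)\|\le C_\varepsilon e^{(L+\varepsilon)|I|},\qquad i=0,1,2,\quad\varepsilon>0.
\end{equation}
This also holds at complex energies, and $L$ is upper semicontinuous in $E\in\mathbb C$.

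Evenness of $v$ is used as follows. The sequences $u_{n\pm m}$ and $u_{m-n}$ solve the equation at phases which differ from $\theta$ by $\|m\alpha\|$ and $\|2\theta+m\alpha\|$, respectively. The substitution $(n,\theta)\mapsto(-n,-\theta)$ preserves $\B$; we call it \textit{reflection}.

\subsection{Global theory of one-frequency cocycles}
Let $L_y$ be the Lyapunov exponent of $S(\cdot+iy)$, and let $\omega(E)=\lim_{y\downarrow0}(L_y-L)/(2\pi y)$. We use the following results of Avila \cite{A4}. The function $y\mapsto L_y$ is even, convex and piecewise affine. If it is positive and affine on an open interval, then the cocycle is uniformly hyperbolic there, and its stable and unstable directions are holomorphic in $x+iy$. On the spectrum of the AMO, $L=\max\{0,\ln|\lambda|\}$, and $\omega=1$ if $|\lambda|>1$.

\section{Resonances at a given scale}

A \textit{scale} is a sequence of integers $N\to\infty$. We suppress its index and pass to subsequences freely. Estimates with error $o(N)$ are uniform on $[-CN,CN]$ for each fixed $C$. Put $x_1=0$ and $x_2=2\theta$.

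\begin{proposition}\label{scales}
Assume $\beta,\delta<\infty$. After passing to a subsequence, and possibly replacing $N$ by a comparable sequence, every scale has the following structure.

For $i=1,2$ there are a number $\chi_i\in[0,\beta]$ and a discrete set $\cR_i\subset\R\setminus\{0\}$. Each $r\in\cR_i$ has a position $m_{i,r}=rN+o(N)$ and a strength $\mu_i(r)\in(0,\infty)$, and
\begin{enumerate}
\item[(a)] $\br{x_i+m_{i,r}\alpha}=e^{-\mu_i(r)N+o(N)}$, while $\br{x_i+j\alpha}=e^{o(N)}$ for all other $j$;
\item[(b)] for every interval $I$,
$$-\sum_{j\in I}\ln\br{x_i+j\alpha}=\chi_i|I|+N\sum_{m_{i,r}\in I}\mu_i(r)+o(N).$$
\end{enumerate}
Moreover, the scale is of one of two types.

\smallskip\noindent{\bf Type I.} $N=q$ is a denominator, $\chi_1=\chi_2=0$, $\cR_1=\Z\setminus\{0\}$, $m_{1,r}=rq$, and $\mu_1\equiv b>0$. One of the following holds.
\begin{enumerate}
\item[(Ia)] $\theta$ is not completely resonant and $\cR_2=\emptyset$.
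\item[(Ib)] $\theta$ is not completely resonant and $\cR_2=\xi+\Z$ with $\xi\notin\Z$. Either $\mu_2\equiv s\le b$, or $\mu_2=b$ except at one point $r^*$, where $\mu_2(r^*)>b$.
\item[(Ic)] $\theta$ is completely resonant, $\cR_2=\cR_1$, $m_{2,r}=k_0+rq$, and $\mu_2\equiv b$.
\end{enumerate}

\noindent{\bf Type II.} $\cR_1=\emptyset$, and $\cR_2$ is empty or consists of one point $r^*$. If $\chi_1+\chi_2>0$, there are a scale $q=o(N)$ of type I and integers $|k|\le q/2$ such that, for $|lq|\le CN$,
\begin{equation}\label{micro}
\|lq\alpha\|\le e^{-\chi_1q+o(q)},\qquad\|2\theta+(k+lq)\alpha\|\le e^{-\chi_2q+o(q)} .
\end{equation}
If $\theta$ is completely resonant, then $\cR_2=\emptyset$ and $\chi_1=\chi_2$. If it is not and $\chi_2>0$, then $|k|\ge cq$.
\end{proposition}

We call such a scale \textit{admissible}, and we call $r^*$ the \textit{exceptional} point.

\begin{proof}
Suppose that along a subsequence $\|j\alpha\|\le e^{-cN}$ for some $0<j\le CN$. The same bound holds for the largest denominator $q\le j$, and $q$ is comparable to $N$ because $\beta<\infty$. We replace $N$ by $q$ and put $b=\lim-q^{-1}\ln\|q\alpha\|$. This is type I. Otherwise $\br{j\alpha}=e^{o(N)}$ for $|j|\le CN$, and this is type II.

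Given a denominator $q$, choose $|k|\le q/2$ minimizing $\|x_i+k\alpha\|$. Let $\epsilon$ and $\eta$ be the representatives of $q\alpha$ and $x_i+k\alpha$ in $[-\frac12,\frac12]$. Then $x_i+(k+lq)\alpha\equiv\eta+l\epsilon$. If $N|\epsilon|\to0$, then \eqref{cf} gives
\begin{equation}\label{class}
\|x_i+j\alpha\|\ge\frac1{5q}\qquad\text{for }|j|\le CN,\ j\not\equiv k\pmod q .
\end{equation}

In type I, this proves (a) for $i=1$, and also for $i=2$ in case (Ic). If $\theta$ is not completely resonant, take $i=2$ and let $\xi=\lim k/q$ and $s_l=\lim-q^{-1}\ln|\eta+l\epsilon|$. Then $s_l\le\delta|\xi+l|$. The triangle inequality shows that at most one $s_l$ exceeds $b$, and that all $s_l$ are equal if one of them is less than $b$. In particular they all vanish if $\xi=0$. This gives (Ia) or (Ib).

In type II, at most one $j$ can satisfy $\|2\theta+j\alpha\|\le e^{-cN}$, since the difference of two such $j$ would be a frequency resonance. Unless $2\theta+j\alpha\in\Z$, the limit of $j/N$ is nonzero because $\delta<\infty$. This proves (a).

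If some denominator is comparable to $N$, then Lemma \ref{period}, applied $O(1)$ times, gives (b) with $\chi_i=0$. Otherwise we may assume that $q=q_n=o(N)$ and $N=o(q_{n+1})$. Put $J=N/q$ and
$$\chi_i=\lim-q^{-1}\ln(|\eta|+J|\epsilon|).$$
Cut $I$ into blocks of length at most $q$. By Lemma \ref{period} and \eqref{class}, the sum in (b) equals $-\sum_{k+lq\in I}\ln\br{\eta+l\epsilon}+o(N)$.

The term with the smallest $|\eta+l\epsilon|$ is described by (a). The other terms differ from $-\ln(|\eta|+J|\epsilon|)$ by $O(J)=o(N)$ in total. This is clear if $|\eta|$ exceeds a large multiple of $J|\epsilon|$. Otherwise it follows from Stirling's formula, since the $p$-th smallest $|\eta+l\epsilon|$ is at least $p|\epsilon|/4$ for $p\ge2$. This proves (b) and \eqref{micro}.

Finally, $\chi_2\le\chi_1\le\lim-q^{-1}\ln|\epsilon|\le\beta$, so $q$ is of type I if $\chi_1+\chi_2>0$. If $\theta$ is completely resonant, then $\eta=0$ and $\chi_1=\chi_2$. If not, the bound $|k|\ge cq$ follows from $\chi_2>0$ and $\delta<\infty$.
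\end{proof}

For an admissible scale put
$$\cR=\{0\}\cup\cR_1\cup\cR_2,\qquad\chi=\chi_1+\chi_2,\qquad\mu_r=\mu_1(r)+\mu_2(r),$$
where $\mu_i=0$ off $\cR_i$. Define
$$\Omega(t)=\chi|t|+\sum_{r\in\cR\cap(0,t]}\mu_r,\qquad \Phi(t)=L|t|-\Omega(t),\qquad\Lambda=L-\chi .$$
By \eqref{defB} and (b), every admissible scale satisfies
\begin{equation}\label{Omega}
\Omega(t)\le\B|t|\qquad(t\in\R).
\end{equation}
If the scale comes from a sequence realizing the $\limsup$ in \eqref{defB}, then equality holds at some $t\ne0$. Outside case (Ic), each $r\in\cR\setminus\{0\}$ lies in exactly one $\cR_i$, and we write $m_r$ for its position.

\begin{proof}[Proof of Proposition \ref{arith}(1),(2)]
Comparison with $\phi_\varepsilon$ gives
$$\sum_{j\in(0,m)}\ln\br{x_i+j\alpha}\le o(|m|),$$
so $\B\ge\max\{\beta,\delta\}$. We may thus assume $\beta,\delta<\infty$.

If $\theta$ is completely resonant, then $\Omega(t)$ equals $2b\lfloor|t|\rfloor$ or $2\chi_1|t|$, and $b=\beta$ occurs when $\beta>0$. Hence $\B=2\beta$. In the other cases, the strongest phase resonance in $(0,t]$ contributes at most $\delta|t|$ to $\Omega(t)$, and everything else contributes at most $2\beta|t|$. If $\delta=0$, then $\cR_2=\emptyset$ and $\chi_2=0$, so $\Omega(t)\le\beta|t|$.
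\end{proof}

\section{Absence of eigenvalues}

\subsection{Upper bounds on transfer matrices}
Put
$$\rho(m)=\min\{\|m\alpha\|,\|2\theta+m\alpha\|\}.$$
We say that a solution is \textit{concentrated} at the scale $N$ if $\sum_{\sigma N\le|n|\le N/\sigma}u_n^2\to0$ for every $\sigma>0$. An $\ell^2$ solution is concentrated at every scale.

\begin{lemma}\label{test}
Suppose some solution $u$ is concentrated at the scale $N$. Let $|I|\le CN$. Let $m_1,\dots,m_p\in I$, with $p$ fixed, be at distance at least $cN$ from each other and from the ends of $I$. Assume $\rho(m_i)\le e^{-\nu_iN+o(N)}$, where $\nu_1\ge\dots\ge\nu_p\ge0$. Then
$$\max_{I'\subset I}\|M_{I'}\|\le\exp\big(L|I|-(\nu_3+\dots+\nu_p)N+o(N)\big).$$
\end{lemma}
\begin{proof}
Let $I=[n_1,n_2]$. Let $\mathsf H$ be the $|I|\times(|I|+2)$ submatrix of $H_{v,\alpha,\theta}-E$ with rows in $I$ and columns in $[n_1-1,n_2+1]$. Let $\varsigma_1\le\dots\le\varsigma_{|I|}$ be its singular values. Deleting two columns $j<j'$ leaves a block triangular matrix with determinant $\pm P_{[j+1,j'-1]}$. By \eqref{MP}, it therefore suffices to bound $\prod\varsigma_i$.

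For each $i$, one of the sequences $u_{n-m_i}$ and $u_{m_i-n}$, restricted to the columns, is a vector $\phi_i$ with $\|\mathsf H\phi_i\|\le C\rho(m_i)\|\phi_i\|$. By concentration, the Gram matrix of the normalized $\phi_i$ tends to the identity. The eigenvalues of $\mathsf H^*\mathsf H$ are $0,0,\varsigma_1^2,\varsigma_2^2,\dots$. So the min--max principle gives $\varsigma_{i-2}\le e^{-\nu_iN+o(N)}$ for $3\le i\le p$.

Next, $\mathsf H\mathsf H^*$ is the sum of $(H_{v,\alpha,\theta}|_I-E)^2$ and a projection of rank two. Hence, for $\varepsilon>0$,
\begin{align*}
\prod_i\max\{\varsigma_i,\varepsilon\}&\le\det(\mathsf H\mathsf H^*+\varepsilon^2)^{1/2}\\
&\le(1+\varepsilon^{-2})\,|\det(H_{v,\alpha,\theta}|_I-E-\mathrm i\varepsilon)|\le C_\varepsilon e^{(L(E+\mathrm i\varepsilon)+\varepsilon)|I|}.
\end{align*}
Since $\prod_i\varsigma_i\le\prod_{i\le p-2}(\varsigma_i/\varepsilon)\prod_i\max\{\varsigma_i,\varepsilon\}$, the lemma follows on letting $\varepsilon\to0$.
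\end{proof}

\begin{lemma}\label{upper}
At an admissible scale we have
\begin{equation}\label{up}
\|M_I\|\le e^{\Lambda|I|+o(N)}\qquad\text{for all }I\subset[-CN,CN],
\end{equation}
provided that one of the following holds, with $q$ as in \eqref{micro}:
\begin{enumerate}
\item[(i)] $\chi=0$;
\item[(ii)] $\theta$ is not completely resonant, and some solution is concentrated at the scale $q$;
\item[(iii)] $\theta$ is completely resonant, $L\ge\chi$, and some solution satisfies $\|U(\pm\lfloor q/2\rfloor)\|\le e^{-Lq/2+o(q)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Case (i) is \eqref{furman}.

In case (ii), fix a large integer $K$. An interval of length $Kq$ contains at least $K-2$ points $lq$ at distance at least $q/2$ from its ends. The same is true of the points $k+lq$, which we use only if $\chi_2>0$. By \eqref{micro} and Lemma \ref{test} at the scale $q$, the transfer matrix over this interval has norm at most $e^{(K\Lambda+C)q+o(q)}$, with $C$ independent of $K$. The bound is uniform, since the lemma applies to every sequence of such intervals. Hence
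$$\ln\|M_I\|\le(\Lambda+C/K+o(1))|I|+O(Kq).$$
Now use $q=o(N)$ and let $K\to\infty$.

In case (iii), let $I_0=[n_1,n_2]$ have length $q$ or $q+1$, with $n_1+n_2=k_0$. We claim that
\begin{equation}\label{block}
\|M_{I_0}(\theta+z)\|\le e^{o(q)}(1+e^{Lq}z^2),\qquad z\in\R .
\end{equation}
By \eqref{green} and \eqref{furman}, the four determinants in \eqref{MP} are at most $e^{o(q)}$ in modulus at $z=0$. We have $P_I(\theta+z)=P_{k_0-I}(\theta-z)$. So the two diagonal determinants, and the sum of the two off-diagonal ones, are even in $z$. By Taylor's formula and \eqref{furman}, these three quantities obey the bound in \eqref{block}. Since $\det M_{I_0}=1$, the product of the off-diagonal determinants obeys the square of that bound. This proves \eqref{block}.

Taking $z\equiv lq\alpha$ and using \eqref{micro} with $\chi=2\chi_1$, we get $\|M_{I_0+lq}\|\le e^{\Lambda q+o(q)}$. Multiplying these bounds gives \eqref{up}.
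\end{proof}

\subsection{Lower bounds on eigenfunctions}
For $u\in\ell^2$ put
$$T(m)=\Big(\sum_{|n|\ge|m|-1}u_n^2\Big)^{1/2}.$$

\begin{lemma}\label{tunnel}
Let $u\in\ell^2$ be a solution, and let $\overline M(m)$ be the largest norm of a transfer matrix over an interval between $0$ and $m$. For large $|m|$,
$$|m|\,\rho(m)\,\overline M(m)\,T(m)\ge c .$$
\end{lemma}
\begin{proof}
By reflection we may take $m>0$. We omit the argument $m$ in $\rho$, $\overline M$ and $T$. One of the sequences $u_{n-m}$ and $u_{m-n}$, say $\tilde u$, solves the equation with the potential changed by $O(\rho)$. It satisfies $\|\tilde U(m)\|\ge c$ and $\|\tilde U(0)\|\le T$. Summing the increments of the Wronskian from $+\infty$ gives
$$|\det(U(m),\tilde U(m))|\le C\rho\sum_{n\ge m}|u_n\tilde u_n|\le C\rho T .$$
Write $M_{[0,m-1]}^{-1}\tilde U(m)=aU(0)+wU(0)^\perp$, where $U(0)^\perp$ is a unit vector orthogonal to $U(0)$. Then $|w|\le C\rho T$. By variation of constants, the left side differs from $\tilde U(0)$ by at most $Cm\rho\overline M$. So $|a|\le T+Cm\rho\overline M$. Applying $M_{[0,m-1]}$ we obtain
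$$c\le|a|T+|w|\overline M\le T^2+Cm\rho\overline MT.$$
Since $T\to0$, the lemma follows.
\end{proof}

\begin{proposition}\label{lower}
If $u\in\ell^2$ is a solution, then $L\ge\B$. If in addition $\theta$ is not completely resonant, then $\limsup_{|n|\to\infty}|n|^{-1}\ln\|U(n)\|\ge\B-L$.
\end{proposition}
\begin{proof}
Lemma \ref{tunnel} and \eqref{furman} give $L\ge\max\{\beta,\delta\}$. In particular $\beta,\delta<\infty$.

\smallskip\noindent\textbf{Case 1: $\theta$ is not completely resonant.}
Take an admissible scale at which equality holds in \eqref{Omega} for some $t\ne0$. By Lemma \ref{upper}, \eqref{up} holds. It suffices to find $m$ with $|m|$ comparable to $N$ and
\begin{equation}\label{tail}
T(m)\ge e^{-(L-\B)|m|-o(N)},
\end{equation}
since \eqref{tail} implies both assertions. If $\chi=\B$, this follows from \eqref{up} and $\|U(N)\|\ge\|M_{[0,N-1]}\|^{-1}$.

If $\chi<\B$, equality in \eqref{Omega} also holds at the last point of $\cR$ in $(0,t]$. Choose $r\in\cR\setminus\{0\}$ of least modulus with $\Omega(r)=\B|r|$. We claim that $\mu_r$ is the largest strength in $(0,r]$.

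Otherwise the largest strength occurs at some $r'$ strictly between $0$ and $r$. Consider the map $t\mapsto t-r'$ if $r'\in\cR_1$, and $t\mapsto r'-t$ if $r'\in\cR_2$. By the triangle inequality, it sends each resonance between $r'$ and $r$, including $r$, to a resonance of at least the same strength. So \eqref{Omega} gives $\Omega(r)-\Omega(r')\le\B|r-r'|$. Hence $\Omega(r')=\B|r'|$, contradicting the choice of $r$.

We now have
$$\rho(m_r)\overline M(m_r)\le e^{\Phi(r)N+o(N)} .$$
In type II this is immediate from \eqref{up}. In type I, apply Lemma \ref{test} to $0$ and the positions of the resonances in $(0,r]$. We use the interval between $0$ and $m_r$, enlarged by $\sigma N$ on each side, and let $\sigma\to0$. The two strengths omitted in the lemma are those of $0$ and $r$. Since $\Phi(r)=(L-\B)|r|$, Lemma \ref{tunnel} gives \eqref{tail}.

\smallskip\noindent\textbf{Case 2: $\theta$ is completely resonant.}
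We must show that $L\ge2\beta$. This is the main theorem of \cite{Liu26}; we give a short proof for completeness.

If $L<2\beta$, there are denominators $q\to\infty$ such that $\epsilon=\|q\alpha\|$ satisfies $\epsilon^2e^{Lq}\le e^{-cq}$. Let $I=[n_1,n_2]$ have length $q$, with $n_1+n_2\in\{k_0,k_0+1\}$. Put $\zeta_I=\tr M_I$. Then $\zeta_I(\theta+z)=\zeta_{k_0-I}(\theta-z)$, and $k_0-I$ is $I$ or $I-1$. Moreover
$$\zeta_I(x)-\zeta_{I-1}(x)=\big(v(x+(n_2-q)\alpha)-v(x+n_2\alpha)\big)P_{[n_1,n_2-1]}(x).$$
It follows that $|\zeta_I'(\theta)|\le\epsilon e^{Lq+o(q)}$. By Taylor's formula, the numbers $\zeta_j=\zeta_{I+jq}(\theta)$ satisfy $\zeta_1-\zeta_0\to0$.

Let $X=M_{[n_1,-1]+jq}$ and $Y=M_{[0,n_2]+jq}$. Then $\zeta_j=\tr XY$, and the Cayley--Hamilton theorem gives
$$\zeta_jU(jq)=XU(n_1+(j+1)q)+Y^{-1}U(n_1+jq).$$
Shifting the interval of $X$ by $q$, and that of $Y$ by $-q$, changes these matrices by at most $\epsilon e^{Lq/2+o(q)}=o(1)$. Hence
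$$\zeta_jU(jq)=U((j+1)q)+U((j-1)q)+o(1).$$
Taking $j=0$ gives $\zeta_0\to0$, so $\zeta_1\to0$. Taking $j=1$ then gives $U(0)+U(2q)\to0$, which is impossible.
\end{proof}

\section{Anderson localization}

In this section $\omega(E)=1$, $g:=L-\B>0$, and $u$ is a subexponential solution. In particular $\beta,\delta<\infty$.

If $\theta$ is completely resonant, then $u_{k_0-n}$ is also a solution. By splitting $u$ into its even and odd parts, we may and do assume that $u_{k_0-n}=\pm u_n$ in this case.

Fix an admissible scale at which \eqref{up} holds. This is automatic in type I. In type II it will be verified in Section \ref{end}. By \eqref{Omega},
\begin{equation}\label{Phi}
\Lambda\ge g,\qquad\Phi(t)\ge g|t| .
\end{equation}
By \eqref{up} and the Arzel\`a--Ascoli argument, along a subsequence the limit
$$f(t)=\lim\frac1N\ln\|U(\lfloor tN\rfloor)\|$$
exists locally uniformly. It is $\Lambda$-Lipschitz, $f(0)=0$, and $f\le0$. Our goal is the following.

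\begin{proposition}\label{profile}
$f(t)\le-g|t|$ for all $t\in\R$.
\end{proposition}

Suppose that the endpoints of $I$, divided by $N$, tend to $t_1$ and $t_2$, and let $t_1<t<t_2$. Then \eqref{green} and \eqref{up} give
\begin{equation}\label{G}
\limsup\frac{\ln|P_I|}N+f(t)\le\max\{f(t_1)+\Lambda(t_2-t),\ f(t_2)+\Lambda(t-t_1)\}.
\end{equation}

\subsection{Interpolation}
We begin with a version of the zero count of \cite{HS} that holds for all irrational $\alpha$.

\begin{lemma}\label{factor}
We have $P_{[-n,n]}(x)=G_n(x)\,Q_n(2\cos2\pi x)$, where $Q_n$ is a monic polynomial of degree $2n+o(n)$. Uniformly on $\T$, $\ln|G_n|=2nL+o(n)$ and $G_n'/G_n=o(n)$.
\end{lemma}
\begin{proof}
For some $y_0>0$ we have $L_y=L+2\pi|y|$ when $|y|\le y_0$. So the cocycle is uniformly hyperbolic for $0<|y|<y_0$. Neither coordinate axis is invariant under $S$. Hence, for all but countably many such $y$, the holomorphic stable and unstable directions avoid both axes on the line $\Im z=y$. On such a line, the upper left entry of $M_{[-n,n]}(z)$ is comparable to the expansion along the unstable direction. Unique ergodicity then gives
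$$\frac1{2n}\ln|P_{[-n,n]}(z)|\to L+2\pi|\Im z| .$$
The functions on the left are subharmonic and uniformly bounded above. So the convergence also holds in $L^1_{\rm loc}$ on $\{|\Im z|<y_0\}/\Z$. Taking Laplacians, the counting measure of the zeros, divided by $2n$, tends to twice the Lebesgue measure on the real circle.

Since $P_{[-n,n]}$ is even, its zeros $w$ in $|\Im z|\le y_0/2$ are the zeros of $Q_n(2\cos2\pi z)$ for a monic polynomial $Q_n$ of degree $2n+o(n)$. Moreover
$$\frac1{2n}\ln|Q_n(2\cos2\pi z)|=\frac1{2n}\sum_w\ln|2\sin\pi(z-w)|\to2\pi|\Im z|\quad\text{in }L^1_{\rm loc}.$$
Thus the functions $\frac1{2n}\ln|G_n|$, which are harmonic on $|\Im z|<y_0/2$, tend to $L$ in $L^1_{\rm loc}$. They therefore converge locally uniformly, together with their derivatives.
\end{proof}

Given $0<4\sigma\le\ell$, we write
$$n=\lfloor\ell N\rfloor,\qquad d=\deg Q_n,\qquad I_j=[j-n,j+n],$$
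$$c_j=2\cos2\pi(\theta+j\alpha),\qquad J_0=\{j:|j|\le(\ell-\sigma)N\}.$$
Note that $d+1-|J_0|=2\sigma N+o(N)$, and that
\begin{equation}\label{cdiff}
|c_j-c_l|=\br{(j-l)\alpha}\br{2\theta+(j+l)\alpha}\qquad\text{if }c_j\ne c_l .
\end{equation}
For $j\ne l$, the equality $c_j=c_l$ holds only if $\theta$ is completely resonant and $j+l=k_0$. Also $4-c_j^2=\br{2\theta+2j\alpha}^2$ unless $c_j=\pm2$.

\begin{lemma}\label{interp}
Let $\mathcal J$ be a list of $d+1$ integers in which each value $c_j$ occurs at most twice. Assume that each value occurring twice is at distance at least $e^{-o(N)}$ from the other values and from $\pm2$. Put
$$\Pi_j=\prod_{l\in\mathcal J,\ c_l\ne c_j}|c_j-c_l| .$$
Let $p_j=|P_{I_j}|$ if $c_j$ occurs once, and $p_j=|P_{I_j}|+|P'_{I_j}|$ if it occurs twice. Then $p_j\ge e^{2\ell LN-o(N)}\,\Pi_j$ for some $j\in\mathcal J$.
\end{lemma}
\begin{proof}
The residues of $Q_n(c)/\prod_{l\in\mathcal J}(c-c_l)$ add up to $1$. We have $P_{I_j}=P_{[-n,n]}(\theta+j\alpha)$. So, by Lemma \ref{factor} and the separation assumption, the residue at $c_j$ is at most $e^{-2\ell LN+o(N)}p_j/\Pi_j$ in modulus.
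\end{proof}

Put $n_0=k_0/2$ if $\theta$ is completely resonant, and $n_0=0$ otherwise. Define
$$\gamma_\sigma=\sum_{|i-n_0|\le\sigma N}v'(\theta+i\alpha)\,u_i^2 .$$
In the completely resonant case $\gamma_\sigma=0$, because the summand is odd about $n_0$.

\begin{lemma}\label{small}
For $j\in J_0$,
$$|P_{I_j}|\le e^{(2\ell-\sigma)\Lambda N+o(N)},\qquad|P'_{I_j}|\le e^{2\ell\Lambda N+o(N)}\big(|\gamma_{\sigma/4}|+e^{-\sigma\Lambda N/4}\big).$$
\end{lemma}
\begin{proof}
The first bound is \eqref{G} at $t=0$. For the second, write $I_j=[n_1,n_2]$. Then
$$P'_{I_j}=-\sum_{i\in I_j}v'(\theta+i\alpha)\phi_i^-\phi_i^+,\qquad\phi_i^-=P_{[n_1,i-1]},\quad\phi_i^+=P_{[i+1,n_2]} .$$
If $|i-n_0|>\sigma N/4$, one of these two intervals contains $0$ at distance at least $\sigma N/4-C$ from its ends. By \eqref{green} and \eqref{up}, $|\phi_i^-\phi_i^+|\le e^{(2\ell-\sigma/4)\Lambda N+o(N)}$.

For the other $i$, note that $\phi^\pm$ solve the same equation as $u$. Write $\phi^\pm=a_\pm u+w_\pm\hat u$, where $\hat u$ is the solution with initial vector $U(0)^\perp$. By \eqref{up}, $|a_-|\le e^{\Lambda|n_1|+o(N)}$ and $|a_+|\le e^{\Lambda n_2+o(N)}$. Computing Wronskians gives $|w_-|=|u_{n_1-1}|$ and $|w_+|=|u_{n_2+1}|$, and both are at most $e^{o(N)}$. Finally, $|u_i|\le e^{o(N)}$ and $|\hat u_i|\le e^{\sigma\Lambda N/4+o(N)}$. Therefore
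$$|\phi_i^-\phi_i^+-a_-a_+u_i^2|\le e^{(2\ell-\sigma/4)\Lambda N+o(N)} .$$
Summing over $i$ proves the lemma.
\end{proof}

\begin{lemma}\label{gamma}
If $\theta$ is not completely resonant, then $|\gamma_\sigma|\ge e^{-o(N)}$ for every sufficiently small $\sigma>0$.
\end{lemma}
\begin{proof}
Take $\ell=4\sigma$ so small that $\cR\cap[-2\ell,2\ell]=\{0\}$. Let $\mathcal J$ consist of $J_0$ and a second copy of a subinterval of $J_0$ with $d+1-|J_0|$ points. By \eqref{cdiff} and Proposition \ref{scales}, Lemma \ref{interp} applies, and $\Pi_j=e^{-2\ell\chi N+o(N)}$. So $p_j\ge e^{2\ell\Lambda N-o(N)}$ for some $j\in J_0$. Lemma \ref{small} now forces $|\gamma_{\sigma/4}|\ge e^{-o(N)}$.
\end{proof}

\subsection{Between the resonances}
A \textit{gap} is the closure of a component of $\R\setminus\cR$.

\begin{lemma}\label{gap}
On a bounded gap $[r,r']$,
\begin{equation}\label{V}
f(t)=\max\{f(r)-\Lambda(t-r),\ f(r')-\Lambda(r'-t)\}.
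\end{equation}
On an unbounded gap with endpoint $r$, $f(t)=f(r)-\Lambda|t-r|$.
\end{lemma}
\begin{proof}
Let $t\notin\cR$. Take $\ell$ so small that $\cR$ meets $[-2\ell,2\ell]$ only at $0$, and meets neither $[t-2\ell,t+2\ell]$ nor $(2t,2t+2\ell]$. Let $\mathcal J=J_0\cup J_1$, where $J_1$ is the interval of $d+1-|J_0|$ integers starting at $\lceil(t+\sigma)N\rceil$.

No sum or difference of two elements of $\mathcal J$ is the position of a resonance. So Lemma \ref{interp} applies with $\Pi_j=e^{-2\ell\chi N+o(N)}$, and $p_j\ge e^{2\ell\Lambda N-o(N)}$ for some $j\in\mathcal J$. Repeated values occur only in $J_0$, and only in the completely resonant case, where $\gamma_{\sigma/4}=0$. By Lemma \ref{small}, $j$ must therefore lie in $J_1$. Apply \eqref{G} to $I_j$ and let $\sigma\to0$. We obtain
\begin{equation}\label{local}
f(t)\le\max\{f(t-\ell),f(t+\ell)\}-\Lambda\ell\qquad\text{for all small }\ell .
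\end{equation}

Now let $[r,r']$ be any bounded subinterval of a gap. For $0<\Lambda'<\Lambda$, let $F$ be the right side of \eqref{V} with $\Lambda'$ in place of $\Lambda$. Since $F$ is $\Lambda'$-Lipschitz, \eqref{local} shows that $f-F$ has no interior maximum. Hence $f\le F$. Letting $\Lambda'\to\Lambda$ gives ``$\le$'' in \eqref{V}, and the Lipschitz bound gives ``$\ge$''. For an unbounded gap, send one endpoint to infinity and use $f\le0$.
\end{proof}

\subsection{At the resonances}
Suppose $\theta$ is not completely resonant, and let $r\in\cR\setminus\{0\}$. Define
$$\tilde f(t)=\begin{cases}f(r+t),&r\in\cR_1,\\ f(r-t),&r\in\cR_2,\end{cases}\qquad\qquad h=f+\tilde f .$$
Thus $h(0)=f(r)$. The map $t\mapsto r\pm t$ used here preserves $\cR$, so $\tilde f$ also satisfies Lemma \ref{gap}. Hence $h$ is convex on each gap. On a bounded gap $[p,p']$,
\begin{equation}\label{min}
\min_{[p,p']}h=\max\{f(p)+\tilde f(p'),\ f(p')+\tilde f(p)\}-\Lambda(p'-p).
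\end{equation}
Indeed, $h$ is the maximum of this constant and of the two functions $h(p)-2\Lambda(t-p)$ and $h(p')-2\Lambda(p'-t)$. These two functions cross in $[p,p']$, at a value not exceeding the constant.

\begin{lemma}\label{wronski}
Let $t_1<0<t_2$. If $h(t)<h(0)$ for all $t\in[t_1,t_2]\setminus\{0\}$, then
$$f(r)\le\mu_r+\max\{h(t_1),h(t_2)\}.$$
\end{lemma}
\begin{proof}
Let $\tilde u_i=u_{m_r\pm i}$, with the same sign as in $\tilde f$. It solves the equation at a phase $\theta+\eta$, where $|\eta|=e^{-\mu_rN+o(N)}$. The Wronskian $W_i=u_i\tilde u_{i+1}-u_{i+1}\tilde u_i$ satisfies
\begin{equation}\label{dW}
W_i-W_{i-1}=\big(v(\theta+i\alpha)-v(\theta+\eta+i\alpha)\big)u_i\tilde u_i .
\end{equation}
Put $e_0=h(0)-\mu_r$ and suppose that the conclusion fails. Then $|W_i|\le e^{(e_0-c)N}$ at $i=\lfloor t_1N\rfloor$ and at $i=\lfloor t_2N\rfloor$. By \eqref{dW}, $|W_{-1}|\le e^{e_0N+o(N)}$. Since $\|\tilde U(0)\|=e^{h(0)N+o(N)}$, it follows that
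$$\|\tilde U(0)-aU(0)\|\le e^{e_0N+o(N)}\qquad\text{for some $a$ with }|a|=e^{h(0)N+o(N)} .$$
Propagating this estimate gives $|\tilde u_i-au_i|\le e^{(e_0+C\sigma)N}$ for $|i|\le\sigma N$, with $C$ independent of $\sigma$. So the sum of \eqref{dW} over $|i|\le\sigma N$ equals
$$-\eta a\gamma_\sigma+O\big(e^{(e_0-\mu_r+2C\sigma)N}\big).$$
For small $\sigma$, Lemma \ref{gamma} shows that this has modulus at least $e^{e_0N-o(N)}$. The remaining terms between $t_1N$ and $t_2N$ contribute at most $e^{(e_0-c')N}$ for some $c'>0$, by the hypothesis on $h$. This contradicts the bounds on $W$ at the two ends.
\end{proof}

In type I we have $\Lambda=L$. Let $\ell_1$ be the length of the shortest gap. It equals $1$ in cases (Ia) and (Ic), and $\|\xi\|$ in case (Ib).

\begin{lemma}\label{site}
At a scale of type I, let $r\in\cR\setminus\{0\}$ satisfy $\mu_r<L\ell_1$. Then one of the two neighbors $r'$ of $r$ in $\cR$ satisfies
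$$f(r)\le\mu_r+f(r')-L|r-r'| .$$
\end{lemma}
\begin{proof}
\textbf{Cases (Ia) and (Ib).}
Let $p_1<0<p_2$ be the neighbors of $0$ in $\cR$, and let $t_i$ minimize $h$ between $0$ and $p_i$. If both $h(t_i)<h(0)$, then Lemma \ref{wronski} applies by convexity. Otherwise its conclusion is trivially true. By \eqref{min},
$$f(r)\le\mu_r+\max_{i=1,2}\Big(\max\{\tilde f(p_i),\ f(p_i)+f(r)\}-L|p_i|\Big).$$
Since $f(p_i)\le0$ and $\mu_r<L|p_i|$, the terms containing $f(r)$ can be dropped. This is the assertion.

\smallskip\noindent\textbf{Case (Ic).}
Here $N=q$, $\mu_r=2b<L$, and $f$ is even. Take $\ell=\frac12$ and $\sigma$ small, and put $m=rq$. Let $K$ be the interval of $d+1-|J_0|$ integers starting at $\lceil\sigma q\rceil$, and let
$$\mathcal J=\big(J_0\setminus(k_0-K)\big)\cup(K+m)\cup(K-m).$$
Because $k_0-K$ has been removed, no sum of two elements of $\mathcal J$ is the position of a phase resonance. Frequency resonances occur only within the triples $\{j,j+m,j-m\}$ with $j\in K$. So Lemma \ref{interp} applies, with $\Pi_j=e^{-2bq+o(q)}$ on these triples and $\Pi_j=e^{o(q)}$ elsewhere.

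By Lemma \ref{small}, the index $j$ given by Lemma \ref{interp} lies in one of the triples. Thus $|P_{I_j}|\ge e^{(L-2b)q-o(q)}$. By Lemma \ref{gap}, $f(t)\le-L\|t\|$. So \eqref{G} gives $|P_{I_j}|\le e^{6L\sigma q+o(q)}$ for $j\in K$. For small $\sigma$ we conclude that $j\in K\pm m$.

Apply \eqref{G} at $\pm r$, let $\sigma\to0$, and use \eqref{V}. We obtain
$$L-2b+f(r)\le\tfrac L2+\max_\pm f(r\pm\tfrac12)=\max\{f(r-1),f(r),f(r+1)\}.$$
Since $L>2b$, the term $f(r)$ on the right can be dropped.
\end{proof}

\subsection{Proof of Proposition \ref{profile}}
By Lemma \ref{gap} and \eqref{Phi}, it suffices to prove that $f(r)\le-g|r|$ for $r\in\cR$. Call the points of $\cR\setminus\{0,r^*\}$ \textit{ordinary}.

\smallskip\noindent\textbf{Case 1: the scale is not of type (Ib) with $b\ge L\ell_1$.}
In type II there are no ordinary points. In type I, every ordinary point has $\mu_r<L\ell_1$; in cases (Ia) and (Ic) this is the inequality $\Phi(1)>0$.

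Start at an ordinary point $r$ and apply Lemma \ref{site} repeatedly. Each step increases $f$ by at least a fixed positive amount. So the resulting path never turns back. Since $f\le0$, it reaches $0$ or $r^*$. If it reaches $0$, then $f(r)\le-\Phi(r)$. This finishes the proof when there is no exceptional point.

Suppose that $r^*$ exists. By reflection we may assume $r^*>0$. Put $z=f(r^*)$. All ordinary points have strength $b$, so $t\mapsto r^*-t$ preserves them and their strengths. Also $\Phi$ increases with $|r|$ on $\cR\cap(-\infty,r^*)$. Adding the inequalities along the path gives, for ordinary $r$,
\begin{equation}\label{paths}
f(r)\le\begin{cases}-\Phi(r),&r<0,\\ \max\{-\Phi(r),\ z-\Phi(r^*-r)\},&0<r<r^*,\\ z-\Phi(r^*-r),&r>r^*.\end{cases}
\end{equation}
For $r>r^*$ we have $\Phi(r^*-r)=\Phi(r)-\Phi(r^*)$. In view of \eqref{Phi}, it therefore remains to prove that $z\le-\Phi(r^*)$.

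Assume that $z>-\Phi(r^*)$, and let $h(t)=f(t)+f(r^*-t)$. The point $t^*=r^*/2$ is the midpoint of a gap $[p,r^*-p]$, and
$$\Phi(r^*)=2\Phi(t^*)-\mu_{r^*} .$$
By \eqref{paths} and $z\le0$, both $f(p)$ and $f(r^*-p)$ are at most $-\Phi(p)$. So \eqref{V} gives
\begin{equation}\label{mid}
h(t^*)\le-2\Phi(t^*)=-\Phi(r^*)-\mu_{r^*}<z-\mu_{r^*} .
\end{equation}
For ordinary $r<0$, \eqref{paths} gives $h(r)\le z-2\Phi(r)<z$. For ordinary $0<r\le p$ it gives $f(r)\le-\Phi(r)$, and then
$$h(r)\le\max\{z-2\Phi(r),\ -\Phi(r)-\Phi(r^*-r)\}<z .$$
Here we used $\Phi(r)+\Phi(r^*-r)=\Phi(r^*)+\mu_{r^*}-b\ge\Phi(r^*)$. In type II, Lemma \ref{gap} gives $h(t)=z-2\Lambda|t|$ for $t\le0$.

By convexity on the gaps, $h<z=h(0)$ on $(-\infty,t^*]\setminus\{0\}$, and $h(t)\to-\infty$ as $t\to-\infty$. Apply Lemma \ref{wronski} with $t_2=t^*$ and $t_1$ very negative. It gives $z\le\mu_{r^*}+h(t^*)$, contradicting \eqref{mid}.

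\smallskip\noindent\textbf{Case 2: the scale is of type (Ib) and $b\ge L\ell_1$.}
By reflection we may take $\xi=\ell_1\le\frac12$. Put $L_1=L\xi$ and $L_2=L(1-\xi)$, so that $L_1\le L_2$. Since $\Phi(\xi)>0$, we have $\mu_\xi<L_1\le b$. So all phase resonances have the same strength $s<L_1$.

Write $A_j=f(j)$ and $B_j=f(j+\xi)$. Lemma \ref{site} gives
\begin{equation}\label{Bj}
B_j\le s+\max\{A_j-L_1,\ A_{j+1}-L_2\}.
\end{equation}
In particular $B_0$ and $B_{-1}$ are at most $s-L_1$.

Lemma \ref{site} does not apply at an integer $j\ne0$. Instead we use Lemma \ref{wronski} on an interval containing both $0$ and $\xi$. Let $h(t)=f(t)+f(j+t)$, and let $t_1$ and $t_2$ minimize $h$ on $[\xi-1,0]$ and $[\xi,1]$. If $h(t_1)$, $h(\xi)$ and $h(t_2)$ are all less than $h(0)$, the lemma applies by convexity. So in every case
$$A_j\le\max\{h(\xi),\ b+h(t_1),\ b+h(t_2)\}.$$
Put $\bar A=\max\{A_{j-1},A_j,A_{j+1}\}$. By \eqref{min} and \eqref{Bj},
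\begin{align*}
h(t_1)&=\max\{B_{j-1},\ B_{-1}+A_j\}-L_2\le s-L+\bar A,\\
h(t_2)&=\max\{B_0+A_{j+1},\ A_1+B_j\}-L_2\le s-L+\bar A,\\
h(\xi)&=B_0+B_j\le\max\{2(s-L_1)+A_j,\ 2s-L+\bar A\}.
\end{align*}
Since $s<L_1\le b$ and $L-b-s=\Phi(1)>0$, it follows that
$$A_j\le-\Phi(1)+\max\{A_{j-1},A_{j+1}\}\qquad(j\ne0).$$
Iterating, we get $A_j\le-|j|\Phi(1)=-\Phi(j)$.

Finally, let $r\in\xi+\Z$, and let $r'$ be its neighbor farther from $0$. Then \eqref{Bj} gives $f(r)\le\max\{-\Phi(r),f(r')\}\le-g|r|$. \qed

\subsection{The decay rate}\label{end}
Proposition \ref{profile} is now proved at all scales of type I. Consider a scale of type II with $\chi>0$, and apply the proposition to the associated scale $q$, which is of type I. It shows that $u$ is concentrated at the scale $q$. If $\theta$ is completely resonant, Lemma \ref{gap} at that scale also gives $\|U(\pm\lfloor q/2\rfloor)\|\le e^{-Lq/2+o(q)}$. So Lemma \ref{upper} applies, and \eqref{up} holds.

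Thus Proposition \ref{profile} holds at every admissible scale. Since every scale has an admissible subsequence, up to comparable rescaling,
\begin{equation}\label{decay}
\limsup_{|n|\to\infty}|n|^{-1}\ln\|U(n)\|\le-g .
\end{equation}

We claim that equality holds. If $\theta$ is not completely resonant, this is Proposition \ref{lower}. If $\theta$ is completely resonant and $\beta=0$, then $g=L$, and it follows from \eqref{furman}.

In the remaining case take a scale of type (Ic) with $b=\beta$, so that $g=L-2b$. Lemma \ref{gap} gives $f(\pm\frac12)=-L/2$. So the proof of \eqref{block} applies at this scale, and with $z\equiv q\alpha$ it gives $f(\frac32)\ge-L/2-g$. By \eqref{V}, $\max\{f(1),f(2)\}\ge-g$. This proves the claim.

\section{Proof of main results}

\noindent\textbf{Proof of Theorem \ref{main}:}
Part (1) is Proposition \ref{lower}. For part (2), every subexponential solution is a linear combination of solutions of the kind treated in Section 5. By \eqref{decay} it lies in $\ell^2$. Constancy of the Wronskian shows that such solutions span a space of dimension at most one. The decay rate was found in Section \ref{end}. \qed

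\medskip
We use two standard facts, valid at every phase for all the operators considered here; see \cite{DF}.

First, by Shnol's theorem, spectrally almost every $E$ has a nonzero polynomially bounded solution, and every such $E$ lies in the spectrum. So localization in a set follows once all such solutions with energy in that set decay exponentially.

Second, the absolutely continuous spectrum does not depend on the phase \cite{LS}, and it lies in the closure of $\{L=0\}$ by the Ishii--Pastur theorem. Since $L$ is continuous \cite{BJ}, there is no absolutely continuous spectrum in $\{L>0\}$.

Corollary \ref{amo} follows at once from these facts and Theorem \ref{main}.

\medskip\noindent\textbf{Proof of Theorem \ref{thm-gaa}:}
The potential $v_1$ is even and analytic. By \cite[Section 3.2]{WXYZZ}, an energy $E$ in the spectrum has $L(E)>0$ exactly when $|\tau E+2\lambda|>2$. In that case $\omega(E)=1$ and
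$$e^{L(E)}=\frac{|\tau E+2\lambda|+\sqrt{(\tau E+2\lambda)^2-4\tau^2}}{2(1+\sqrt{1-\tau^2})} .$$
This can be rewritten as
$$|\tau E+2\lambda|=2\cosh L(E)+2\sqrt{1-\tau^2}\,\sinh L(E).$$
The right side increases with $L(E)$. So on the spectrum the two sets in the theorem are $\{L>\B\}$ and $\{0<L<\B\}$, and Theorem \ref{main} applies. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{thm-mosaic}:}
Suppose $a_\kappa(E)\ne0$. Let $u$ solve the mosaic equation, and put $w_n=u_{\kappa n}$. Then
$$a_\kappa u_{\kappa n+j}=a_{\kappa-j}w_n+a_jw_{n+1}\qquad(0\le j\le\kappa).$$
So $u$ is nonzero, polynomially bounded, square summable or exponentially decaying exactly when $w$ is. The equation at the site $\kappa n$ becomes
$$w_{n+1}+w_{n-1}+2\lambda a_\kappa\cos2\pi(\theta+n\kappa\alpha)\,w_n=(Ea_\kappa-2a_{\kappa-1})w_n .$$
This is the AMO equation with frequency $\kappa\alpha$ and coupling $\lambda a_\kappa(E)$.

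If $w\ne0$ is polynomially bounded, its energy lies in the spectrum of this AMO. When $|\lambda a_\kappa|>1$, the Lyapunov exponent there is $\ln|\lambda a_\kappa|$ and the acceleration is $1$. Theorem \ref{main} now gives (1), and it excludes eigenvalues in (2). The Lyapunov exponent of the mosaic model is positive on the set in (2) by \cite[Section 3.1]{WXYZZ}, so that set carries no absolutely continuous spectrum. \qed

\appendix
\section{Phases with $\B=2\beta+\delta$}

We prove Proposition \ref{arith}(3). Fix $\vartheta\in(\beta/\delta_0,\frac12)$ and a large integer $m_0$. We construct increasing integers $m_\nu$ and nested closed arcs
$$K_\nu=-m_\nu\alpha+m_\nu e^{-\delta_0m_\nu}[1,2]\subset\T$$
such that, for $\nu\ge1$,
\begin{equation}\label{avoid}
\|x+j\alpha\|\ge\tfrac12e^{-\delta_0|j|}\qquad\text{for }x\in K_\nu,\quad m_{\nu-1}<|j|\le m_\nu .
\end{equation}

Given $K_{\nu-1}$, take a very large denominator $q$ such that $\epsilon=\|q\alpha\|=e^{-(\beta+o(1))q}$. By equidistribution, at least $c|K_{\nu-1}|q$ integers $k\in[\vartheta q,(1-\vartheta)q]$ have $-k\alpha$ in the middle third of $K_{\nu-1}$. By \eqref{cf}, at most $C\ln q+Cqe^{-\delta_0m_{\nu-1}}$ of them violate
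\begin{equation}\label{good}
\|(j-k)\alpha\|\ge e^{-\delta_0|j|}\qquad\text{for }m_{\nu-1}<|j|\le2\delta_0^{-1}\ln q .
\end{equation}
Since $m_{\nu-1}$ is large, some $k$ satisfies both conditions. Put $m_\nu=k+\nu q$. Then $K_\nu$ lies within $(\nu+1)\epsilon$ of $-k\alpha$, so $K_\nu\subset K_{\nu-1}$.

We check \eqref{avoid}. For $|j|\le2\delta_0^{-1}\ln q$ it follows from \eqref{good}. For larger $|j|$ with $j\not\equiv k\pmod q$, we have $\|x+j\alpha\|\ge1/(4q)$, which suffices. If $j\equiv k\pmod q$ and $j\ne m_\nu$, then $|j|\ge\vartheta q$ and $\|x+j\alpha\|\ge\epsilon/2\ge e^{-\delta_0\vartheta q}$. For $j=m_\nu$ it holds by the definition of $K_\nu$.

Let $2\theta$ be the common point of the arcs. By \eqref{avoid} and the definition of $K_\nu$, we have $\delta(\alpha,\theta)=\delta_0$.

Now consider the sum in \eqref{defB} with $m=m_\nu$, taken with its minus sign. The $\nu$ factors $\br{lq\alpha}$ with $1\le l\le\nu$, and the $\nu$ factors $\br{2\theta+(k+lq)\alpha}$ with $0\le l<\nu$, each contribute at least $(\beta-o(1))q$. The factor $\br{2\theta+m_\nu\alpha}$ contributes $(\delta_0-o(1))m_\nu$. By comparison with $\phi_\varepsilon$, all the other factors together contribute at least $-o(m_\nu)$. Since $m_\nu/(\nu q)\to1$, we obtain $\B\ge2\beta+\delta_0$. The reverse inequality is Proposition \ref{arith}(1). \qed

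\end{document}
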